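\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate,bbm}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sech}{sech}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jap}[1]{\langle#1\rangle}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\bg}{{\mathbf g}}
\newcommand{\pp}{{\mathrm{pp}}}
\newcommand{\ac}{{\mathrm{ac}}}
\newcommand{\sic}{{\mathrm{sc}}}
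\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\1}{\mathbbm{1}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{corollary}[theorem]{\bf Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{\bf Definition}

\begin{document}

\title[Solitons and turbulent radiation]{Solitons and turbulent radiation for the cubic Szeg\H{o} equation on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cubic Szeg\H{o} equation, soliton resolution, Hankel operators, continuous spectrum, inverse spectral problem}

\begin{abstract}
We describe the long-time behaviour of every solution of the cubic Szeg\H{o} equation on the line whose initial datum is square integrable and tends to zero at infinity. The point spectrum of the associated Hankel operator produces solitons and breathers. The continuous spectrum produces a radiation whose entire mass escapes to infinite frequency (on time average, for the singular continuous part). The absolutely continuous part does not disperse, and we compute its limiting mass density. We also solve the inverse spectral problem for all compact Hankel operators with square integrable symbols, and prove the conjecture of G\'erard and Pushnitski that a multiple singular value always forces the growth of Sobolev norms.
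\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The cubic Szeg\H{o} equation and its long-time behaviour}

We write $H^2$ for the Hardy space of the upper half-plane $\bbC_+$. It consists of those $f\in L^2(\bbR)$ whose Fourier transform $\wh f(\xi)=\int f(x)e^{-ix\xi}dx$ vanishes for $\xi<0$. The inner product $\jap{\cdot,\cdot}$ of $L^2(\bbR)$ is linear in the first argument, $\norm{\cdot}$ is the corresponding norm, and $\bbP_+$ is the orthogonal projection onto $H^2$. Sobolev spaces are denoted by $W^{s,2}$, and $D=-i\partial_x$.

The \emph{cubic Szeg\H{o} equation}
\begin{equation}
i\partial_tu=\bbP_+(\abs{u}^2u),\qquad u(0)=u_0\in H^2,
\label{a1}
\end{equation}
was introduced on the circle by G\'erard and Grellier \cite{GG1} and on the line by Pocovnicu \cite{Po1,Po2}. G\'erard and Pushnitski \cite{GP2} extended its flow continuously to all of $H^2$. Its Lax operator is the anti-linear Hankel operator $H_uf=\bbP_+(u\overline f)$. The square $H_u^2$ is self-adjoint, non-negative and possibly unbounded. If $E$ is its projection-valued spectral measure, then
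$$
\rho(\Delta)=\jap{E(\Delta)u,u}
$$
is a measure on $(0,\infty)$ of total mass $\norm u^2$, and it is conserved by the flow.

So far, the long-time behaviour has been studied for data in $W^{1/2,2}$. For such data $H_u$ is Hilbert--Schmidt and $\rho$ is discrete. Pocovnicu \cite{Po2} proved soliton resolution for generic rational data. G\'erard and Pushnitski \cite{GP1} solved the inverse spectral problem for all rational data, and deduced that the $W^{1,2}$ norm is generically unbounded. Recently, G\'erard and Grellier \cite{GG3} proved the resolution into solitons and travelling breathers for data in $W^{1/2,2}$ all of whose singular values are simple.

In this paper we make no assumption on the regularity of the datum or on the spectrum of $H_u$. We only impose a condition at spatial infinity. Put $P_\eps=E((\eps,\infty))$.

\begin{definition*}
A function $u\in H^2$ is \emph{localised} if $\norm{\1_{\abs x>r}P_\eps}\to0$ as $r\to\infty$, for every $\eps>0$.
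\end{definition*}

Every $u\in H^2$ such that $u(x)\to0$ as $\abs x\to\infty$ is localised. So is $\bbP_+\phi$ for any $\phi\in L^2(\bbR)$ tending to zero at infinity, and so is every $u\in H^2\cap W^{1/2,2}$; see Lemma~\ref{lma.ex}.

Let us split the solution along the pure point, absolutely continuous and singular continuous subspaces of $H_{u(t)}^2$:
$$
u(t)=u_\pp(t)+u_\ac(t)+u_\sic(t).
$$
The three terms are orthogonal and their norms do not depend on $t$. Let $\lambda_j^2$ be the atoms of $\rho$, and denote their masses by $2\pi c_j$. For each $c>0$ the set $J_c=\{j:c_j=c\}$ is finite. Our main result is as follows.

\begin{theorem}\label{thm.main}
Let $u_0\in H^2$ be localised, and let $t\to+\infty$.
\begin{enumerate}[\rm (i)]
\item
For each $c$ with $J_c\ne\varnothing$ there is a rational function $v_c(t)$ of degree $\abs{J_c}$, located at $x=ct+o(t)$, such that
$$
\lim_{\delta\to0}\lim_{t\to\infty}\Bigl\lVert u_\pp(t)-\sum_{c>\delta}v_c(t)\Bigr\rVert=0 .
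$$
The function $v_c(t)$ is the soliton or breather profile with the spectral data \eqref{a7} below.
\item
There is a function $\sigma\in L^1(\bbR)$, given by \eqref{a9} below, such that
$$
\int\chi(x)\abs{u_\ac(t,x)}^2dx\to\int\chi(x)\sigma(x)dx
$$
for every bounded continuous $\chi$. At the same time, $\norm{\1_{D\le\xi}\,u_\ac(t)}\to0$ for every $\xi>0$.
\item
For all $r,\delta>0$, the norm of $u_\sic(t)$ outside the region $r<\abs x<\delta t$ tends to zero. Moreover, for every $\xi>0$,
\begin{equation}
\lim_{T\to\infty}\frac1T\int_0^T\Bigl(\sup_{y\in\bbR}\norm{u_\sic(t)}_{L^2(y-1,y+1)}+\norm{\1_{D\le\xi}\,u_\sic(t)}\Bigr)dt=0 .
\label{a2}
\end{equation}
\end{enumerate}
Relation \eqref{a2} holds for every $u_0\in H^2$, localised or not.
\end{theorem}

Thus the usual picture of quantum dynamics is reversed: the point spectrum moves ballistically, while the absolutely continuous spectrum stays in place. The profiles $v_c(t)$ remain at bounded frequencies, so the mass that escapes to infinite frequency, on time average, is exactly the mass of the continuous part of $\rho$. This kind of turbulence cannot occur in $W^{1/2,2}$, where the norm is conserved. In $H^2$ it is typical.

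\begin{corollary}\label{cr.gen}
For $u_0$ in a dense $G_\delta$ subset of $H^2$, and for every $\xi>0$,
$$
\lim_{T\to\infty}\frac1T\int_0^T\norm{\1_{D\le\xi}\,u(t)}\,dt=0 .
$$
\end{corollary}

Some condition at infinity is necessary in Theorem~\ref{thm.main}(i); see Section~\ref{sec.tan}. All three spectral types occur among localised data. Indeed, by a theorem of Pushnitski and Treil \cite[Theorem 2.1]{PT}, every finite measure with compact support in $(0,\infty)$ is the measure $\rho$ of some function $u(x)=\int_0^\infty(a-ix)^{-1}d\nu(a)$ with $\nu$ finite and positive.

\subsection{The position operator}

To state the remaining results we need the operator $B$ on $H^2$ and the functional $I_+$, defined by
$$
\wh{Bf}=i\frac{d\wh f}{d\xi},\qquad I_+f=\wh f(0+),\qquad \Dom B=\{f\in H^2:\wh f\in W^{1,2}(0,\infty)\}.
$$
This is the adjoint of multiplication by $x$, and $Bf=xf+\frac1{2\pi i}I_+f$. We shall see that $u$ is localised if and only if $\Ran P_\eps\subset\Dom B$ for all $\eps>0$.

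Let $u$ be localised and let $\lambda_j^2>0$ be an eigenvalue of $H_u^2$. Put $E_j=E(\{\lambda_j^2\})$ and $u_j=E_ju$. It turns out that
$$
H_uu_j=\lambda_je^{i\varphi_j}u_j
$$
for some real $\varphi_j$. Let $\mu_j$ be the spectral measure, with respect to $u_j$, of the self-adjoint operator $X_j=\Re(E_jBE_j)$ on $\Ran E_j$.

\subsection{The inverse spectral problem for compact Hankel operators}

If $H_u$ is compact, we call
\begin{equation}
\{(\lambda_j,e^{i\varphi_j},\mu_j)\}_{j\ge1}
\label{a3}
\end{equation}
the \emph{spectral data} of $u$. Given such a sequence, consider the space $\bigoplus_jL^2(\mu_j)$. Let $\bu_j$ be the constant function $1$ in the $j$th summand, and let $\bg_j=\lambda_j^{-1}e^{i\varphi_j}\bu_j$. For $f\in L^2(\mu_j)$ put
\begin{equation}
\calB f=xf+\jap{f,\bg_j}\sum_ka_{kj}\bg_k,
\label{a4}
\end{equation}
where
$$
a_{jj}=-\frac i{4\pi},\qquad
a_{kj}=\frac i{2\pi}\,\frac{\lambda_k^2-\lambda_j\lambda_ke^{i(\varphi_j-\varphi_k)}}{\lambda_j^2-\lambda_k^2},\quad k\ne j .
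$$

\begin{theorem}\label{thm.inv}
The spectral data define a bijection from the set of all $u\in H^2$ with compact $H_u$ onto the set of all finite or infinite sequences \eqref{a3} such that
\begin{itemize}
\item $\lambda_1>\lambda_2>\dots>0$, and $\lambda_j\to0$ if the sequence is infinite;
\item the $\varphi_j$ are real;
\item the $\mu_j$ are non-zero, finitely supported positive measures on $\bbR$, and $\sum_j\mu_j(\bbR)<\infty$.
\end{itemize}
The multiplicity $d_j$ of $\lambda_j$ is the number of atoms of $\mu_j$. For a finite sequence,
\begin{equation}
u(z)=\frac1{2\pi i}\sum_{j,k}\jap{(\calB-z)^{-1}\bu_k,\bg_j},\qquad z\in\bbC_+ .
\label{a5}
\end{equation}
For an infinite sequence, $u$ is the limit in $H^2$ of the functions \eqref{a5} built from the first $n$ triples. Under the flow \eqref{a1}, with $F_j(z)=\int(x-z)^{-1}d\mu_j(x)$,
\begin{equation}
\frac d{dt}\lambda_j=0,\qquad\frac d{dt}\varphi_j=\lambda_j^2,\qquad\frac d{dt}\frac1{F_j(z)}=\frac1{2\pi}.
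\label{a6}
\end{equation}
\end{theorem}

For finite sequences this is the theorem of \cite{GP1}, in different coordinates.

The profile $v_c(t)$ in Theorem~\ref{thm.main} is the function \eqref{a5} with the data
\begin{equation}
\bigl\{(\lambda_j,\ e^{i(\varphi_j+\lambda_j^2t)},\ 2\pi c\,\delta_{y_j(t)})\bigr\}_{j\in J_c},\qquad y_j(t)=ct+o(t),
\label{a7}
\end{equation}
where $\varphi_j$ refers to $u_0$. If $J_c=\{j\}$, this is the soliton
$$
v_c(t,x)=\frac{2i\lambda_jw_j\,e^{-i(\varphi_j+\lambda_j^2t)}}{x-y_j(t)+iw_j},\qquad w_j=\frac c{2\lambda_j^2}.
$$
Suppose that the points $\lambda_j^2$, $j\in J_c$, are isolated in the spectrum, as always happens in the compact case. Then we prove that one can take $y_j(t)=x_j+ct$, where $x_j$ is the barycentre of $\mu_j$. In this case $v_c$ is an exact solution, namely a soliton or a travelling quasi-periodic breather in the sense of \cite{GG3}. By Theorem~\ref{thm.inv}, every family of solitons with distinct frequencies tending to zero and distinct summable speeds is therefore the asymptotic state of a solution.

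\subsection{The limiting density of the radiation}

Let $M=H_{u_0}^2$ and let $\calK_\ac$ be its absolutely continuous subspace. We will show that there is a self-adjoint operator $X$ on $\calK_\ac$, commuting with $M$, such that
\begin{equation}
\jap{Xf,h}=\lim_{t\to+\infty}\jap{Be^{-itM}f,e^{-itM}h},\qquad f,h\in\calK_\ac\cap\Ran P_\eps,\quad\eps>0 .
\label{a8}
\end{equation}
It is the continuous counterpart of the operators $X_j$. Write the joint spectral measure of $(X,M)$ with respect to $u_\ac(0)$ as $d\mu_\omega(x)\,d\omega$. Then $\mu_\omega(\bbR)=\rho'(\omega)$, the density of the absolutely continuous part of $\rho$. Put $F_\omega(z)=\int(x-z)^{-1}d\mu_\omega(x)$.

\begin{theorem}\label{thm.sigma}
The density in Theorem~\ref{thm.main}(ii) is
\begin{equation}
\sigma(x)=\frac1\pi\int_0^\infty\arg\bigl(1+F_\omega(x+i0)\bigr)\,d\omega ,
\label{a9}
\end{equation}
with the argument in $[0,\pi]$. Suppose that $u_0=\bbP_+\phi$, where $\phi\in L^2(\bbR)$ tends to zero at infinity and $(x-x_0)\phi(x)$ is continuous for some $x_0\in\bbR$. Then $\sigma(x)=0$ for $x<x_0$, and
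\begin{equation}
\sigma(x)=\operatorname{meas}\{\omega>0:\rho'(\omega)>x-x_0\},\qquad x>x_0 .
\label{a10}
\end{equation}
\end{theorem}

For example, if
\begin{equation}
u_0(x)=\frac1\pi\int_0^\infty\frac{e^{ix\xi}}{\xi+2}\,d\xi ,
\label{a11}
\end{equation}
then $u(t)$ tends to zero weakly, while $\abs{u(t,x)}\to\1_{x>0}\sech(\pi x)$ strongly in $L^2(\bbR)$. We do not determine the phase of the radiation.

\subsection{Multiple singular values}

In \cite[Section 9.2]{GP1}, the growth of the $W^{1,2}$ norm is proved for rational data with exactly one multiple singular value. It is conjectured there that any multiple singular value makes the $W^{s,2}$ norms unbounded for large $s$. This is true for all $s>1/2$ and all data.

\begin{theorem}\label{thm.mult}
Let $u_0\in H^2\cap W^{1/2,2}$, and take $y_j(t)=x_j+c_jt$ in \eqref{a7}. Then
\begin{equation}
\lim_{\delta\to0}\lim_{t\to\infty}\Bigl\lVert D^{1/2}\Bigl(u(t)-\sum_{c>\delta}v_c(t)\Bigr)\Bigr\rVert^2=2\pi\sum_j(d_j-1)\lambda_j^2 .
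\label{a12}
\end{equation}
If $d_j\ge2$ for some $j$, then $t^{-\kappa}\norm{u(t)}_{W^{s,2}}\to\infty$ for all $s>1/2$ and $\kappa<2s-1$.
\end{theorem}

When all $d_j=1$, formula \eqref{a12} is the theorem of \cite{GG3}; we see that the simplicity assumption made there is also necessary. The exponent $2s-1$ is the growth rate of Pocovnicu's example \cite{Po2}.

\subsection{Relation to earlier work}

On the circle the inverse problem for compact Hankel operators was solved in \cite{GG2}, with different spectral data, and solutions in $W^{1/2,2}$ are almost periodic. Non-compact inverse problems are studied in \cite{GPT} on the circle, and in \cite{PT} for positive operators. Explicit formulas have also led to soliton resolution for the Benjamin--Ono equation \cite{GGM}, where the radiation is dispersive.

We use the explicit formula of \cite{GP2} and the rank two commutation relation between $B$ and $H_u^2$, which appears in \cite{GP1,GG3}. For data in $W^{1/2,2}$, the fact that eigenvectors lie in $\Dom B$ is proved in \cite{GG3}. The construction of a Hankel operator from a stable semigroup follows Megretskii, Peller and Treil \cite{MPT}. The operator $X$ is a symbol in the sense of Carey and Pincus \cite{CP}, and the integrand in \eqref{a9} has the form of their principal function. Lemma~\ref{lma.WH} is a version of a classical formula of filtering theory \cite{YJ}, and the category argument for Corollary~\ref{cr.gen} is modelled on Simon's \cite{Si2}.

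\subsection{The structure of the paper}

Section~\ref{sec.b} contains the commutation relation and the operator form of the flow. In Section~\ref{sec.c} we prove the main estimate, Lemma~\ref{lma.key}. It allows us to discard the spectrum of $H_u^2$ near zero with an error that depends only on $\rho$, and hence is uniform in time. What remains is a problem about bounded operators. Theorem~\ref{thm.inv} is proved in Section~\ref{sec.d}. The three spectral types are treated in Sections~\ref{sec.e}, \ref{sec.f} and \ref{sec.g}, each by a different method. Theorem~\ref{thm.mult} is proved in Section~\ref{sec.h}.

\section{Hankel operators and the flow map}\label{sec.b}

In this section $u$ and $u_0$ are arbitrary elements of $H^2$.

\subsection{Preliminaries}

Let $S(\xi)f=e^{i\xi x}f$ for $\xi\ge0$, so that $S(\xi)^*=e^{-i\xi B}$. For $z\in\bbC_+$ the resolvent $R(z)=(B-z)^{-1}$ has norm at most $1/\Im z$, and
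$$
R(z)f=\frac{f-f(z)}{x-z},\qquad R(z)^*f=\frac f{x-\overline z},\qquad I_+R(z)f=2\pi if(z).
$$
The operator $B$ has no real eigenvalues. Integration by parts gives
\begin{equation}
\jap{Bf,h}-\jap{f,Bh}=\frac1{2\pi i}\,I_+f\ \overline{I_+h},\qquad f,h\in\Dom B .
\label{b1}
\end{equation}
In particular, $\Im\jap{Bf,f}\le0$.

Write $H=H_u$ and $M=H_u^2$. By definition, $Hk$ is the Cauchy integral
\begin{equation}
(Hk)(z)=\frac1{2\pi i}\int\frac{u(x)\overline{k(x)}}{x-z}\,dx=\frac1{2\pi i}\jap{R(z)u,k},
\label{b2}
\end{equation}
and $\Dom H$ consists of those $k\in H^2$ for which this function is in $H^2$. We recall three facts from \cite[Section 3]{GP2}. The operator $H$ is self-adjoint in the anti-linear sense; in particular $\jap{Hf,h}=\jap{Hh,f}$. Rational functions form a core for $H$. Finally, $H_u^2$ depends continuously on $u\in H^2$ in the strong resolvent sense.

Put $\calK=(\Ker M)^\perp$. On $\calK$ we have the polar decomposition $H=JM^{1/2}$, where $J$ is an anti-unitary involution that commutes with all $E(\Delta)$. On $\Dom H$,
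$$
S(\xi)^*H=HS(\xi),\qquad R(z)H=HR(z)^*,
$$
so $\calK$ is invariant under $S(\xi)^*$. Letting $z\to i\infty$ in \eqref{b2}, we see that $u\perp\Ker H$, that is, $u\in\calK$. For a Borel set $\Delta$ separated from zero we put
$$
u_\Delta=E(\Delta)u,\qquad g_\Delta=JM^{-1/2}u_\Delta,\qquad\text{so that}\quad Hg_\Delta=u_\Delta .
$$
Throughout the paper, $N=(M+1)^{-1}$.

\subsection{The commutation relation}

\begin{lemma}\label{lma.comm}
Let $f,h\in\Dom M$, with $f=Hk$, and let $R=R(z)$. Then
\begin{equation}
2\pi i\bigl(\jap{RMf,h}-\jap{Rf,Mh}\bigr)=\jap{Ru,k}\jap{RHh,u}-\jap{Rf,u}\jap{Ru,h}.
\label{b3}
\end{equation}
\end{lemma}

\begin{proof}
Let $r_z(x)=\frac1{2\pi i}(\overline z-x)^{-1}$ be the reproducing kernel at $z$. Substituting $Rf$ into \eqref{b2} and using partial fractions, we obtain
$$
HRf=R^*Hf+\jap{u,Rf}r_z-\overline{f(z)}R^*u .
$$
We also have $\jap{RMf,h}=\jap{Hh,R^*Hf}$ and $\jap{Rf,Mh}=\jap{Hh,HRf}$. The difference of these two numbers is therefore $f(z)\jap{RHh,u}-\jap{Rf,u}(Hh)(z)$. Now apply \eqref{b2} to $f(z)$ and to $(Hh)(z)$.
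\end{proof}

\subsection{The flow map}

When a solution is under discussion, $H$, $M$, $E$, $u_\Delta$ and $g_\Delta$ refer to $u_0$, while $u_\Delta(t)$ and $g_\Delta(t)$ refer to $u(t)$. Put
$$
L(t)=\frac1{2\pi}\int_0^t\jap{\cdot,e^{-i\tau M}u_0}e^{-i\tau M}u_0\,d\tau,\qquad R(t,z)=(B+L(t)-z)^{-1}.
$$

\begin{proposition}\label{prp.flow}
For every $u_0\in H^2$, the formula
\begin{equation}
(W(t)f)(z)=\frac1{2\pi i}I_+R(t,z)f
\label{b4}
\end{equation}
defines a unitary operator $W=W(t)$ on $H^2$, and
\begin{equation}
W^*u(t)=e^{-itM}u_0,\qquad W^*BW=B+L(t),\qquad W^*H_{u(t)}W=e^{-itM}H .
\label{b5}
\end{equation}
In particular, $W^*H_{u(t)}^2W=M$ and $W^*g_\Delta(t)=g_\Delta$.
\end{proposition}

\begin{proof}
For $u_0\in W^{1,2}$ this is proved in \cite[Section 2]{GP2}; see also \cite[Corollary 2.3]{GG3}. In that case $W(t)=U(t)e^{itM/2}$, where $U(t)$ is the unitary propagator of the Lax pair.

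In general, approximate $u_0$ in $H^2$ by data $u_0^n\in W^{1,2}$. Then $u^n(t)\to u(t)$ in $H^2$ and $L_n(t)\to L(t)$ in norm \cite[Section 4]{GP2}. By the resolvent identity, the functionals $I_+R_n(t,z)$ converge in norm. So $W_n^*$ converges on reproducing kernels, and hence $W_n^*$ and $U_n(t)^*$ converge strongly. The operator $U_n(t)^{-1}$ is the propagator at time $-t$ for the datum $u^n(t)$. The same argument thus shows that $U_n(t)$ converges strongly. Consequently $W$ is unitary and $W_n\to W$ strongly.

The first two identities in \eqref{b5} now pass to the limit, the second one in resolvent form. For rational $f,h$ we also obtain $\jap{H_{u(t)}h,Wf}=\jap{We^{-itM}Hf,h}$. Since $H$ and $H_{u(t)}$ are self-adjoint and rational functions form a core for both, this gives the third identity.
\end{proof}

Combining the proposition with \eqref{b2}, we get
\begin{equation}
u_\Delta(t,z)=\frac1{2\pi i}\jap{R(t,z)e^{-itM}u_0,g_\Delta}.
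\label{b6}
\end{equation}
We shall also use the mean ergodic theorem in the Hilbert--Schmidt class. It shows that for any $f\in\calK$,
\begin{equation}
\frac1t\int_0^t\jap{\cdot,e^{\pm i\tau M}f}e^{\pm i\tau M}f\,d\tau\to\sum_j\jap{\cdot,E_jf}E_jf,\qquad t\to\infty,
\label{b7}
\end{equation}
in operator norm.

\section{Localised symbols}\label{sec.c}

\subsection{Examples and an equivalent condition}

\begin{lemma}\label{lma.ex}
A function $u\in H^2$ is localised if $H_u$ is compact, or if $u=\bbP_+\phi$ with $\phi\in L^2(\bbR)$ tending to zero at infinity.
\end{lemma}

\begin{proof}
In the first case $P_\eps$ has finite rank. In the second case $Hk=\bbP_+(\phi\overline k)$. Write $\phi=\phi_1+\phi_2$, where $\phi_1$ is supported in $[-r_0,r_0]$ and $\norm{\phi_2}_\infty\le\delta$. Estimating the Cauchy integral of $\phi_1\overline k$ pointwise, we find
$$
\norm{\1_{\abs x>r}Hk}\le\bigl(\delta+(r-r_0)^{-1/2}\norm{\phi}\bigr)\norm k,\qquad r>r_0 .
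$$
Every $f\in\Ran P_\eps$ equals $Hk$ with $\norm k\le\eps^{-1/2}\norm f$, and the claim follows.
\end{proof}

Write $\calK_\eps=\Ran P_\eps$.

\begin{lemma}\label{lma.loc}
A function $u\in H^2$ is localised if and only if $\calK_\eps\subset\Dom B$ for all $\eps>0$. In this case $BP_\eps$ is bounded. The flow preserves the class of localised functions.
\end{lemma}

\begin{proof}
If $\calK_\eps\subset\Dom B$, then $BP_\eps$ and $I_+P_\eps$ are bounded by the closed graph theorem. The formula $xf=Bf-\frac1{2\pi i}I_+f$ then shows that $u$ is localised.

Conversely, let $u$ be localised. For $Y>0$ put
$$
Q_Y=-iYR(iY),\qquad B_Y=BQ_Y=-iY+Y^2R(iY).
$$
Apply \eqref{b3} to $Nf$ and $Nh$, where $f\in\calK_\eps$ and $h\in H^2$. Each term on the right contains two resolvents, so $\norm{(NB_Y-B_YN)P_\eps}\le C_\eps$ for all $Y$. The operator $Z=(1-P_{\eps/2})B_YP_\eps$ satisfies
$$
\norm{NZ}\ge\frac{\norm Z}{1+\eps/2},\qquad\norm{ZN}\le\frac{\norm Z}{1+\eps},\qquad\norm{NZ-ZN}\le C_\eps .
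$$
Hence $\norm Z\le C_\eps'$.

The operator $(1-Q_Y)^*$ is multiplication by $x/(x+iY)$. Since $u$ is localised, we can fix $Y_0$ with $\norm{P_{\eps/2}(1-Q_{Y_0})}\le1/2$. From $B_Y=B_{Y_0}Q_Y+(1-Q_{Y_0})B_Y$ we obtain
$$
\norm{B_YP_\eps}\le\norm Z+2Y_0+\tfrac12\norm{B_YP_\eps}.
$$
So $\norm{BQ_YP_\eps}$ is bounded as $Y\to\infty$. Since $Q_Y\to1$ strongly and $B$ is closed, $\calK_\eps\subset\Dom B$. The last assertion follows from \eqref{b5}.
\end{proof}

\subsection{Algebraic identities}

In the rest of this section $u$ is localised. Let $\calD$ be the union of the subspaces $\Ran E([a,b])$ over $0<a<b<\infty$. It is dense in $\calK$ and invariant under $H$, and $B\calD\subset\calK$. For $f,h\in\calD$,
\begin{equation}
I_+Hf=\jap{u,f},\qquad\jap{BHf,h}=\jap{BHh,f}.
\label{c1}
\end{equation}
The first identity is the value at zero of the Fourier transform of $u\overline f$. The second is the derivative at zero of $\jap{S(\xi)^*Hf,h}=\jap{S(\xi)^*Hh,f}$. The first identity can be rewritten as
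\begin{equation}
I_+f=\jap{f,g_\Delta},\qquad f\in\Ran E(\Delta).
\label{c2}
\end{equation}
By \eqref{c1} and \eqref{b1},
\begin{equation}
\jap{BMf,h}-\jap{f,BMh}=\jap{BHh,Hf}-\jap{Hh,BHf}=\frac1{2\pi i}\jap{f,u}\jap{u,h}.
\label{c3}
\end{equation}
Subtracting \eqref{b1} for the pair $f$, $Mh$, we get
\begin{equation}
\jap{BMf,h}-\jap{Bf,Mh}=\frac i{2\pi}\bigl(I_+f\ \overline{I_+Mh}-\jap{f,u}\jap{u,h}\bigr).
\label{c4}
\end{equation}

For an eigenvalue $\lambda_j^2>0$ we write $g_j=g_{\{\lambda_j^2\}}$.

\begin{lemma}\label{lma.blocks}
There are real numbers $\varphi_j$ such that $g_j=\lambda_j^{-1}e^{i\varphi_j}u_j$ and $Hu_j=\lambda_je^{i\varphi_j}u_j$. The operator $X_j$ commutes with $H$, and
\begin{equation}
E_kBE_j=\delta_{kj}X_j+a_{kj}\jap{\cdot,g_j}g_k .
\label{c5}
\end{equation}
Under the flow, $\varphi_j(t)=\varphi_j+\lambda_j^2t$ and $W^*X_j(t)W=X_j+\frac t{2\pi}\jap{\cdot,u_j}u_j$.
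\end{lemma}

\begin{proof}
For $f\in\Ran E_j$ and $h\in\Ran E_k$, identity \eqref{c4} reads
$$
(\lambda_j^2-\lambda_k^2)\jap{Bf,h}=\frac i{2\pi}\bigl(\lambda_k^2\jap{f,g_j}\jap{g_k,h}-\jap{f,u_j}\jap{u_k,h}\bigr).
$$
For $k=j$ it shows that $\lambda_jg_j$ and $u_j$ differ by a unimodular factor; also $Hu_j=\lambda_j^2g_j$. For $k\ne j$ it gives \eqref{c5}. The diagonal case of \eqref{c5} follows from \eqref{b1}.

Put $B_j=E_jBE_j$. By \eqref{c1}, $B_jH=HB_j^*$ on $\Ran E_j$. Multiplying by $H$ on both sides gives $HB_j=B_j^*H$, and so $X_jH=HX_j$. The last assertion follows from \eqref{b5}.
\end{proof}

\subsection{Removing the spectrum near zero}

Put
$$
G=M(M+1)^{-1},\qquad N_\eps=\eps(M+\eps)^{-1},\qquad m(\eps)=\norm u\,\norm{N_\eps u}.
$$
The function $m(\eps)$ depends only on $\rho$ and tends to zero as $\eps\to0$.

\begin{lemma}\label{lma.key}
Let $z\in\bbC_+$ and let $w$ be orthogonal to $(B-z)\calK_\eps$. Then, with an absolute constant $C$,
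$$
\norm{G^{1/2}w}^2\le\Bigl(2\eps+\frac{Cm(\eps)}{\Im z}\Bigr)\norm w^2 .
$$
\end{lemma}

The proof uses only \eqref{b1}, \eqref{c1} and the boundedness of the operators $BP_\eps$. This will matter in Section~\ref{sec.d}.

\begin{proof}
We may assume $w\in\calK$.

\emph{Step 1: a sign.} For $f=(M+1)k\in\calD$, identities \eqref{b1} and \eqref{c3} give
\begin{equation}
\Im\jap{BGf,f}=\Im\jap{BMk,Mk}+\Im\jap{BMk,k}\le0 .
\label{c6}
\end{equation}
By continuity, $\Im\jap{BGf,f}\le0$ on $\calK_\eps$.

\emph{Step 2: a commutator.} Let $f,h\in\calD$. Applying \eqref{c4} to $N_\eps Gf$ and $N_\eps h$, we find
$$
2\pi\eps\abs{\jap{[B,N_\eps]Gf,h}}\le\abs{I_+N_\eps Gf}\,\abs{I_+MN_\eps h}+\abs{\jap{N_\eps Gf,u}}\,\abs{\jap{N_\eps u,h}}.
$$
By \eqref{c2} and the inequality $G\le M$, the first product is at most $\norm{M^{1/2}N_\eps u}^2\norm f\norm h$. Since $MN_\eps\le\eps$, each of the two products is at most $\eps m(\eps)\norm f\norm h$. Thus $\norm{[B,N_\eps]GP_\eps}\le m(\eps)$. By Duhamel's formula,
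$$
\norm{[B,e^{i\tau N_\eps}]GP_\eps}\le\abs\tau m(\eps),\qquad\tau\in\bbR .
$$
Fix $\psi\in C_c^\infty(\bbR)$ with $0\le\psi\le1$, $\psi=1$ on $[0,1/3]$ and $\psi=0$ on $[1/2,1]$. Put $\eta=\psi(N_\eps)$. Then $\Ran\eta\subset\calK_\eps$ and $\eta=1$ on $\calK_{2\eps}$. Fourier inversion gives $\norm{[B,\eta]GP_\eps}\le Cm(\eps)$.

\emph{Step 3: conclusion.} By the hypothesis,
$$
0=\jap{(B-z)\eta G\eta w,w}=\jap{BG\eta w,\eta w}+\jap{[B,\eta]G\eta w,w}-z\norm{G^{1/2}\eta w}^2 .
$$
Taking imaginary parts and using \eqref{c6}, we obtain $\Im z\,\norm{G^{1/2}\eta w}^2\le Cm(\eps)\norm w^2$. Finally, $G(1-\eta^2)\le2\eps$.
\end{proof}

Let $u_0$ be localised. Denote by $B_\eps$ and $L_\eps(t)$ the compressions of $B$ and $L(t)$ to $\calK_\eps$. They are bounded. Put
$$
R_\eps(t,z)=(B_\eps+L_\eps(t)-z)^{-1}P_\eps .
$$

\begin{corollary}\label{cr.trunc}
For every $f\in\calK$ and $b>0$,
$$
\lim_{\eps\to0}\ \sup_{t\in\bbR}\ \sup_{\Im z\ge b}\ \Im z\,\norm{(R(t,z)-R_\eps(t,z))e^{-itM}f}=0 .
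$$
\end{corollary}

\begin{proof}
Let $T=R(t,z)-R_\eps(t,z)$. Then $\norm T\le2/\Im z$, and $T$ vanishes on $(B+L(t)-z)\calK_\eps$. So Lemma~\ref{lma.key}, for the symbol $u(t)$, applies to every vector $w=W(t)T^*h$. Since $\rho$ is conserved, this gives
$$
(\Im z)^2\norm{TG^{1/2}}^2\le4\bigl(2\eps+Cm(\eps)/b\bigr)
$$
for all $t$. The range of $G^{1/2}$ is dense in $\calK$, and $G^{1/2}$ commutes with $e^{-itM}$.
\end{proof}

\section{Inverse spectral problem: proof of Theorem~\ref{thm.inv}}\label{sec.d}

\subsection{The direct problem}

Let $H_u$ be compact. Then $\calK$ is the orthogonal sum of the finite-dimensional spaces $\Ran E_j$. Suppose that an eigenvector $f$ of $X_j$ is orthogonal to $u_j$. By \eqref{c5}, $Bf=X_jf$, which is impossible because $B$ has no real eigenvalues. Hence $u_j$ is cyclic for $X_j$.

We may therefore identify $\Ran E_j$ with $L^2(\mu_j)$, so that $u_j=\bu_j$ and $X_j$ is multiplication by $x$. In particular, $\mu_j$ has $d_j$ atoms, and $\sum_j\mu_j(\bbR)=\norm u^2$. By Lemma~\ref{lma.blocks}, the restriction of $B$ to $\calD$ becomes the operator \eqref{a4}. The same lemma and the rank one resolvent formula give \eqref{a6}.

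\subsection{Surjectivity}\label{sec.surj}

Take any sequence as in the theorem. On $\bigoplus_jL^2(\mu_j)$ define
$$
\bu=\sum_j\bu_j,\qquad\calH(f_j)_j=(\lambda_je^{i\varphi_j}\overline{f_j})_j,\qquad If=\sum_j\jap{f,\bg_j}.
$$
Here $I$ is defined on the set $\calD$ of vectors with finitely many non-zero components. The operator $\calH$ is compact, injective and self-adjoint in the anti-linear sense. For fixed $j$ we have $\abs{a_{kj}}\norm{\bg_k}\le C_j\norm{\bu_k}$, so \eqref{a4} defines $\calB$ on $\calD$. Observe that
$$
a_{kj}-\overline{a_{jk}}=\frac1{2\pi i},\qquad
a_{kj}\lambda_k^{-1}e^{i\varphi_k}=a_{jk}\lambda_j^{-1}e^{i\varphi_j},\qquad\calH\bg_j=\bu_j .
$$
These relations say that \eqref{b1} and \eqref{c1} hold on $\calD$ for $\calB$, $\calH$, $I$ and $\bu$.

\emph{Step 1: the semigroup.} Letting $\eps\to0$ in Lemma~\ref{lma.key}, we see that $(\calB-z)\calD$ is dense for every $z\in\bbC_+$. So the closure of $\calB$, denoted by the same letter, defines a contraction semigroup $T(\xi)=e^{-i\xi\calB}$. The functional $I$ and identity \eqref{b1} extend to $\Dom\calB$.

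Let $\calR=(\calB-z)^{-1}$ and $\calR_\eps=(\calB_\eps-z)^{-1}P_\eps$, where $\calB_\eps$ is the compression as before. If $k\in(\calB-z)\calD$, then $\calR_\eps k=\calR k$ for small $\eps$. By \eqref{b1}, both $\calR_\eps$ and $I\calR_\eps$ are bounded uniformly in $\eps$. Hence $\calR_\eps k\to\calR k$ and $I\calR_\eps k\to I\calR k$ for every $k$. By \eqref{c1} we have $\calR_\eps\calH=\calH\calR_\eps^*$ and $I\calR_\eps\calH f=\jap{\calR_\eps\bu,f}$. In the limit,
\begin{equation}
\calR\calH=\calH\calR^*,\qquad I\calR\calH f=\jap{\calR\bu,f}.
\label{d1}
\end{equation}
Inverting the Laplace transform, we get $T(\xi)\calH=\calH T(\xi)^*$.

\emph{Step 2: stability.} For real $x$, the space $\Ker(\calB-x)$ coincides with $\Ker(\calB^*-x)$, because $T(\xi)$ is contractive. By Step 1 this space is invariant under $\calH$. If it is non-trivial, it contains an eigenvector $f\in L^2(\mu_j)$ of $\calH^2$. Then $If=0$ by \eqref{b1}. So $f$ is an eigenvector of the multiplication operator in $L^2(\mu_j)$ orthogonal to $1$, which is impossible. Thus $\calB$ has no real eigenvalues.

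The orbit $T(\xi)\calH f=\calH T(\xi)^*f$ is relatively compact. Since $\Ran\calH$ is dense, all orbits are relatively compact. For such a contraction semigroup, the space is the sum of the closed span of the eigenvectors with unimodular eigenvalues and of the subspace on which $T(\xi)\to0$ \cite[Section V.2]{EN}. Hence $T(\xi)\to0$ strongly.

\emph{Step 3: the symbol.} For $f\in\Dom\calB$ define $Zf\in H^2$ by $\wh{Zf}(\xi)=IT(\xi)f$. By \eqref{b1},
$$
\frac d{d\xi}\norm{T(\xi)f}^2=-\frac1{2\pi}\abs{IT(\xi)f}^2 .
$$
By Step 2, $Z$ therefore extends to an isometry. It satisfies $ZT(\xi)=S(\xi)^*Z$ and $(Zf)(z)=\frac1{2\pi i}I\calR f$. Put $u=Z\bu$. For any $h\in H^2$, by \eqref{d1},
$$
(Z\calH Z^*h)(z)=\frac1{2\pi i}\jap{\calR\bu,Z^*h}=\frac1{2\pi i}\jap{R(z)u,h}.
$$
Comparing with \eqref{b2}, we find that $H_u=Z\calH Z^*$. Since also $BZ=Z\calB$, the symbol $u$ has the prescribed spectral data. For a finite sequence, the choice $h=Z\sum_j\bg_j$ gives \eqref{a5}.

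\subsection{Uniqueness}

Let $H_u$ be compact, and let $u^\eps$ be the function \eqref{a5} built from those triples of $u$ for which $\lambda_j^2>\eps$. By \eqref{b2} and Corollary~\ref{cr.trunc}, its spectral components satisfy
$$
u_j^\eps(z)=\frac1{2\pi i}\jap{R_\eps(0,z)u,g_j}\to\frac1{2\pi i}\jap{R(z)u,g_j}=u_j(z).
$$
Since $\norm{u_j^\eps}=\norm{u_j}$ for $\eps<\lambda_j^2$, the convergence holds in $H^2$. The components are orthogonal and $\sum_j\norm{u_j}^2<\infty$, so $u^\eps\to u$ in $H^2$. In particular, the spectral data determine $u$. \qed

\section{The point spectrum: proof of Theorem~\ref{thm.main}(i)}\label{sec.e}

Fix $c$ with $J_c\ne\varnothing$ and put $\Delta=\{\lambda_j^2:j\in J_c\}$. It suffices to choose $y_j(t)$ in \eqref{a7} so that
\begin{equation}
\norm{u_\Delta(t)-v_c(t)}\to0 .
\label{e1}
\end{equation}
Indeed, the squared norm in Theorem~\ref{thm.main}(i) then tends to $2\pi\sum_{c_j\le\delta}c_j$.

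\subsection{A uniform bound for the profiles}

Let $\calB(\theta,y)$ and $v$ be the matrix \eqref{a4} and the function \eqref{a5} for the data $(\lambda_j,e^{i\theta_j},2\pi c\,\delta_{y_j})$, $j\in J_c$. The inverse $\calB(\theta,y)^{-1}$ is bounded uniformly in real $\theta$ and $y$; compare \cite[Lemma 9.2]{GP1}. Otherwise $\calB(\theta^n,y^n)f^n\to0$ for some unit vectors $f^n$. Along a subsequence $f^n\to f$, the phases converge, and each $y_j^n$ converges or tends to infinity. The vector $f$ is supported on the indices of the first kind, and it is annihilated by the limiting matrix of this subfamily. This contradicts Step 2 in Section~\ref{sec.surj}.

A real shift of $\calB(\theta,y)$ only changes $y$, and $\calB(\theta,y)-\operatorname{diag}(y)$ is uniformly bounded. So there are $b,C>0$, independent of $\theta$ and $y$, such that
\begin{equation}
\abs{v(z)}\le C\bigl(1+\min_j\abs{\Re z-y_j}\bigr)^{-1},\qquad\abs{\Im z}\le b .
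\label{e2}
\end{equation}
In particular, $v(\cdot-ib)$ is bounded in $L^2$ and in $L^{3/2}$, and $v$ is bounded in every $W^{s,2}$.

Put $F=u_\Delta(t)-v$. Since $\norm{u_\Delta(t)}=\norm v$, H\"older's inequality gives
\begin{equation}
\norm F^2=-2\Re\jap{F,v}=-2\Re\int F(x+ib)\overline{v(x-ib)}\,dx\le C\sup_{\Im z=b}\abs{F(z)}^{1/3}.
\label{e3}
\end{equation}

\subsection{Decoupling}

Fix $\eps<\min\Delta$ and work in $\calK_\eps$. Put $e_j=u_j/\norm{u_j}$ and $B(t)=B_\eps+L_\eps(t)$. All estimates below are uniform on the line $\Im z=b$.

\emph{Step 1: the resolvent.} By \eqref{b7}, $L_\eps(t)/t\to\sum_{\lambda_j^2>\eps}c_j\jap{\cdot,e_j}e_j$ in norm, and $c$ is an isolated eigenvalue of the limit. Let $\Pi_t$ be the spectral projection of $L_\eps(t)/t$ for a small fixed interval around $c$. It converges in norm to the projection $\Pi$ onto the span of the $e_j$, $j\in J_c$.

Let $O$ be the off-diagonal part of $B(t)$ with respect to $\Pi_t$, and let $R^d$ be the resolvent at $z$ of the diagonal part. Then $\norm O\le\norm{B_\eps}$. Using the resolvent identity twice, we obtain
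$$
\Pi_t(R_\eps-R^d)=-\Pi_tR^d\,O\,(1-\Pi_t)R^d\,(1-OR_\eps).
$$
Both $\Pi_tR^d$ and $(1-\Pi_t)R^d$ have norm at most $1/b$. For each $z$, one of them is $O(1/t)$, because the spectra of the two blocks of $L_\eps(t)$ are separated by a distance of order $t$. Since $g_\Delta\in\Ran\Pi$, it follows that
\begin{equation}
\jap{R_\eps(t,z)e^{-itM}u_0,g_\Delta}=\jap{(\Pi_tB(t)\Pi_t-z)^{-1}\Pi_te^{-itM}u_0,g_\Delta}+o(1).
\label{e4}
\end{equation}

\emph{Step 2: the matrix.} The operator $N$ has simple spectrum on $\Ran\Pi$. So its compression to $\Ran\Pi_t$ has orthonormal eigenvectors $e_j^t\to e_j$, with eigenvalues $n_j^t\to(1+\lambda_j^2)^{-1}$. As $\Pi_t$ commutes with $L_\eps(t)$,
$$
(n_j^t-n_k^t)\jap{L(t)e_j^t,e_k^t}=\jap{[L(t),N]e_j^t,e_k^t}.
$$
The analogous identity holds for $e_j$ and $e_k$. The commutator
$$
[L(t),N]=\frac i{2\pi}\jap{\cdot,e^{-i\tau M}Nu_0}e^{-i\tau M}Nu_0\Big|_{\tau=0}^{\tau=t}
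$$
is bounded uniformly in $t$. Therefore
$$
\jap{B(t)e_j^t,e_k^t}=\jap{B(t)e_j,e_k}+o(1),\qquad j\ne k .
$$
The same is true of the imaginary parts of the diagonal entries. Define
$$
y_j(t)=\Re\jap{B(t)e_j^t,e_j^t}=ct+o(t).
$$
By \eqref{b5}, and \eqref{c5} for $u(t)$, the matrix of $\Pi_tB(t)\Pi_t$ in the basis $e^{-it\lambda_j^2}e_j^t$ is $\calB(\varphi(t),y(t))+o(1)$. Up to $o(1)$, the coordinates of $e^{-itM}u_0$ and $g_\Delta$ in this basis are $\norm{u_j}$ and $\lambda_j^{-1}e^{i\varphi_j(t)}\norm{u_j}$. So the right side of \eqref{e4} is $2\pi i\,v_c(t,z)+o(1)$.

\emph{Step 3: removing $\eps$.} By \eqref{b6} and Corollary~\ref{cr.trunc}, the quantity
$$
\limsup_{t\to\infty}\sup_{\Im z=b}\abs{u_\Delta(t,z)-v_c(t,z)}
$$
tends to zero with $\eps$. Here $y_j(t)$ depends on $\eps$. Let $\eps=\eps(t)$ be piecewise constant and tend to zero sufficiently slowly. Then we still have $y_j(t)=ct+o(t)$, and \eqref{e3} gives \eqref{e1}.

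\emph{Step 4: isolated eigenvalues.} Suppose that the points of $\Delta$ are isolated in the spectrum of $M$. Direct integration shows that $(L(t)-ct)e_j$ is bounded and orthogonal to $e_j$. For fixed $\eps$ it follows that $\Pi_t-\Pi=O(1/t)$, and we can choose $e_j^t=e_j+O(1/t)$. Hence
$$
y_j(t)=\jap{X_je_j,e_j}+ct+O(1/t).
$$
So we may use $y_j(t)=x_j+ct$ for every $\eps$. \qed

\subsection{A solution without resolution}\label{sec.tan}

Let
$$
v(t,x)=\frac{2i}{x-2t+\tan x+i}.
$$
This function is bounded and holomorphic in $\bbC_+$, and $\abs v^2=v+\overline v$ on $\bbR$. Since $Yv(t,iY)\to2$ as $Y\to\infty$, Poisson's formula gives $\norm v^2=4\pi$. We have $\bbP_+(\abs v^2v)=v^2+v$ and $i\partial_tv=v^2$, so $u=e^{-it}v$ solves \eqref{a1}. It is the solution given by the flow: replacing $\tan x$ by partial sums of its partial fraction expansion, we obtain rational solutions of the same norm that converge to it.

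Here $H_vv=v$, so $\rho=4\pi\delta_1$ and $u=u_\pp$. But $v(t+\pi/2,x+\pi)=v(t,x)$, so $u(t)$ does not converge to the family of solitons.

\section{The absolutely continuous spectrum: proof of Theorems~\ref{thm.main}(ii) and \ref{thm.sigma}}\label{sec.f}

\subsection{The limiting operator}

Fix $\eps>0$, work in $\calK_\eps$, and put $\calK_{\eps,\ac}=\calK_\eps\cap\calK_\ac$. We have
$$
\wt R(t,z):=e^{itM}R_\eps(t,z)e^{-itM}=\bigl(e^{itM}B_\eps e^{-itM}+\Lambda(t)-z\bigr)^{-1},
$$
where $\Lambda(t)$ is the operator of the quadratic form
$$
\jap{\Lambda(t)f,f}=\frac1{2\pi}\int_0^t\abs{\jap{f,e^{i\tau M}u_0}}^2d\tau .
$$
We pass to the limit in the two terms separately.

By \eqref{c4}, the operator $[N,B_\eps]$ has rank at most two, and it is the commutator of $NB_\eps N$ with $M$. Pearson's theorem \cite[Theorem XI.7]{RS} states that if a bounded operator $Z$ has a trace class commutator with $M$, then $e^{itM}Ze^{-itM}$ converges strongly on the absolutely continuous subspace. The limit preserves this subspace and commutes with $M$. Since $NB_\eps N-B_\eps N^2$ is compact and $N^2$ has dense range, the same conclusion holds for $Z=B_\eps$. The limit is self-adjoint, because $\Im B_\eps$ has rank at most one. These limits are consistent for different $\eps$, and they define the operator $X$ in \eqref{a8}.

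The forms $\jap{\Lambda(t)f,f}$ increase to a limit $\ell[f]\le\infty$. If $\ell[f]<\infty$, the Fourier transform of the measure $\jap{E(\cdot)f,u_0}$ is square integrable on a half-line. By the F.~and M.~Riesz theorem, this measure is absolutely continuous. So $f$ is orthogonal to the cyclic subspace $\mathcal C$ of $M$ generated by $P_\eps(u_\pp(0)+u_\sic(0))$. On $\mathcal C^\perp$ the form $\ell$ depends only on the absolutely continuous component of $f$. It is finite whenever $\jap{E(\cdot)f,u_0}$ has a bounded density, so it is densely defined in $\calK_{\eps,\ac}$.

We now use the monotone convergence theorem for forms \cite{Si1}. It says that $\ell$ is closed, and that $(\Lambda(t)-z)^{-1}$ converges strongly to the resolvent of $\ell$ on the closure of the form domain, and to zero on its orthogonal complement. Let $\Lambda$ be the operator of $\ell$ on $\calK_{\eps,\ac}$. For $\Im z>\norm{B_\eps}$, expand $\wt R(t,z)$ in the Neumann series around $(\Lambda(t)-z)^{-1}$ and pass to the limit term by term. We obtain the norm convergence
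\begin{equation}
\wt R(t,z)f\to
\begin{cases}
(X+\Lambda-z)^{-1}f,&f\in\calK_{\eps,\ac},\\
0,&f\in\mathcal C .
\end{cases}
\label{f1}
\end{equation}
By Vitali's theorem, \eqref{f1} holds for all $z\in\bbC_+$.

\subsection{A Wiener--Hopf factorisation}

\begin{lemma}\label{lma.WH}
Let $p=P_\eps u_\ac(0)$. For $z\in\bbC_+$,
$$
\jap{(X+\Lambda-z)^{-1}p,p}=\int_\eps^\infty\log(1+F_\omega(z))\,d\omega .
$$
\end{lemma}

\begin{proof}
By analytic continuation we may take $z$ real, with $z<-\norm{B_\eps}$. The operator $X-z$ is then positive and commutes with $M$. Put $\wt p=(X-z)^{-1/2}p$. The left side equals $\jap{(1+\wt\Lambda)^{-1}\wt p,\wt p}$, where $\wt\Lambda$ is defined like $\Lambda$, with $\wt p$ in place of $u_0$.

The spectral density of $\wt p$ is $w(\omega)=\1_{\omega>\eps}F_\omega(z)$, a non-negative integrable function. Identify the cyclic subspace of $\wt p$ with $L^2(w\,d\omega)$, so that $\wt p=1$. This subspace reduces $\wt\Lambda$, and on it the form of $\wt\Lambda$ is $\frac1{2\pi}\int_0^\infty\abs{\wh{fw}(\tau)}^2d\tau$.

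Let $k=\bbP_+\log(1+w)\in H^2$ and $f=e^{-k}$. Since $\Re k\ge0$, we have $1-f\in H^2\cap H^\infty$. The function $e^k$ is outer, with $\abs{e^k}^2=1+w$. So $e^k-1=e^k(1-f)$ is square integrable and belongs to $H^2$. On the real line,
$$
fw=\overline{(e^k-1)}+(1-f),\qquad\text{hence}\qquad\bbP_+(fw)=1-f .
$$
By Parseval's identity, the value of the form of $\wt\Lambda$ on $f$ and any $h$ in the form domain is $\int(1-f)\overline hw\,d\omega$. (To justify this, replace $1-f(\omega)$ by $1-f(\omega+i\delta)$ and let $\delta\to0$.) Thus $(1+\wt\Lambda)f=1$, and the quantity we want is $\int fw\,d\omega$. Finally, compare the leading terms of the Cauchy integrals in $\bbP_+(fw)=1-e^{-k}$ at $i\infty$. This gives $\int fw\,d\omega=\int\log(1+w)\,d\omega$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.main}(ii) and of \eqref{a9}}\label{sec.f3}

The exponential representation of the Herglotz function $1+F_\omega$ reads
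$$
\log(1+F_\omega(z))=\int\frac{\gamma(x,\omega)}{x-z}\,dx,\qquad\gamma(x,\omega)=\frac1\pi\arg(1+F_\omega(x+i0)).
$$
Letting $z\to i\infty$, we find $\int\gamma(x,\omega)dx=\rho'(\omega)$. So the function \eqref{a9} satisfies $\int\sigma=\norm{u_\ac(t)}^2$. By \eqref{b5},
\begin{equation}
\int\frac{\abs{u_\ac(t,x)}^2}{x-z}\,dx=\jap{R(t,z)e^{-itM}u_\ac(0),e^{-itM}u_\ac(0)}.
\label{f2}
\end{equation}
Replace $R$ by $R_\eps$ using Corollary~\ref{cr.trunc}, let $t\to\infty$ using \eqref{f1} and Lemma~\ref{lma.WH}, and then let $\eps\to0$. We find that \eqref{f2} tends to $\int\sigma(x)(x-z)^{-1}dx$ for all $z\in\bbC_+$. Since the total masses agree, $\abs{u_\ac(t)}^2dx\to\sigma\,dx$ against bounded continuous functions.

The same argument with the second line of \eqref{f1} shows that
\begin{equation}
u_\pp(t)\to0\quad\text{and}\quad u_\sic(t)\to0\quad\text{in }L^2_{\rm loc}(\bbR).
\label{f3}
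\end{equation}

Next, let $\delta>0$ and choose $\Delta\subset(\delta,\infty)$ with $u_\Delta=P_\delta u_\ac(0)$. Up to an error that vanishes with $\eps$ uniformly in $t$, formula \eqref{b6} gives
$$
2\pi i\,u_\Delta(t,z)=\jap{\wt R(t,z)P_\eps u_0,e^{itM}g_\Delta}.
$$
The first vector converges strongly by \eqref{f1}, and the second tends to zero weakly. Letting $\eps\to0$ and then $\delta\to0$, we see that $u_\ac(t)\to0$ weakly. The operator $\1_{0\le D\le\xi}\1_{\abs x<r}$ is compact, and $\norm{\1_{\abs x>r}u_\ac(t)}^2\to\int_{\abs x>r}\sigma$. Hence $\norm{\1_{D\le\xi}u_\ac(t)}\to0$. \qed

\subsection{Symbols with one singular point}

Let us prove \eqref{a10}. Put $T=(B-x_0)R(i)$. Then $THk=\bbP_+(\phi_1\overline k)$, where $\phi_1=\frac{x-x_0}{x-i}\phi$ is continuous and vanishes at infinity. Approximating $\phi_1$ uniformly by rational functions, we see that this operator is compact. So $TP_\eps$ is compact.

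Let $f\in\calK_{\eps,\ac}$ and $f_t=e^{-itM}f$. Then $f_t\to0$ weakly, so $\norm{Tf_t}\to0$ and $I_+f_t\to0$. By \eqref{b1},
$$
\jap{(B-x_0)f_t,f_t}=\jap{(B-i)Tf_t,f_t}=\jap{Tf_t,(B+i)f_t}+\frac1{2\pi i}I_+Tf_t\ \overline{I_+f_t}\to0 .
$$
Thus $X=x_0$ and $F_\omega(z)=\rho'(\omega)/(x_0-z)$. Then $\gamma(\cdot,\omega)$ is the indicator function of the interval $(x_0,x_0+\rho'(\omega))$, and \eqref{a10} follows. \qed

\smallskip
The function \eqref{a11} is continuous apart from a logarithmic singularity at $x_0=0$, and it tends to zero at infinity. On the Fourier side, $M$ is the square of the integral operator with the kernel $\pi^{-1}(\xi+\eta+2)^{-1}$. The Mehler--Fock transform (see \cite[Section 9.1]{PT}) takes this integral operator to multiplication by $\sech\pi k$ in $L^2((0,\infty),k\tanh\pi k\,dk)$, and it takes $\wh u_0$ to $2\pi\sech\pi k$. So $\rho$ is absolutely continuous, with $\rho'(\omega)=k$ at $\omega=\sech^2\pi k$. By \eqref{a10}, $\sigma(x)=\1_{x>0}\sech^2\pi x$. Moreover,
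$$
\int\abs{u(t,x)}^4dx=2\norm{H_{u(t)}u(t)}^2=2\int\omega\,d\rho(\omega)=\int\sigma(x)^2dx .
$$
So the weak convergence $\abs{u(t)}^2\to\sigma$ is strong in $L^2$. By Scheff\'e's lemma it is also strong in $L^1$, and hence $\abs{u(t)}\to\sqrt\sigma$ in $L^2$.

\section{The singular continuous spectrum: proof of Theorem~\ref{thm.main}(iii)}\label{sec.g}

\subsection{The location of the mass}

Let $u_0$ be localised. The region $\abs x\le r$ is covered by \eqref{f3}. Next,
$$
\int\frac{\abs{u_\sic(t,x)}^2}{1+x^2/t^2}\,dx=t\Im\jap{R(t,it)e^{-itM}u_\sic(0),e^{-itM}u_\sic(0)}.
$$
By Corollary~\ref{cr.trunc}, we may replace $R$ by $R_\eps$ with a uniformly small error. By \eqref{b7}, $(B_\eps+L_\eps(t))/t$ converges in norm to an operator that vanishes on the continuous subspace. So the integral tends to $\norm{u_\sic(0)}^2$, and the mass in the region $\abs x\ge\delta t$ tends to zero.

\subsection{An inequality at fixed time}

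In the rest of this section $u_0\in H^2$ is arbitrary. The idea of the proof of \eqref{a2} is as follows. On the singular spectrum, the two terms on the right of \eqref{b3} must nearly cancel. So $u_\sic(t)$ can only concentrate where $u(t)$ is correlated with the vectors $g_\Delta(t)$. On the continuous spectrum, the flow destroys such correlations.

Fix a compact set $K\subset[a,b]\subset(0,\infty)$ of Lebesgue measure zero which contains no atoms of $\rho$. For a finite Borel partition $\calP$ of $K$, from which we discard the $\rho$-null sets, and for $f\in L^2(\bbR)$, put
$$
l(\calP)=\sum_{\Delta\in\calP}\diam\Delta,\qquad
\abs f_{\calP,t}^2=\sum_{\Delta\in\calP}\frac{\abs{\jap{f,g_\Delta(t)}}^2}{\rho(\Delta)}\le\frac{\norm f^2}a .
$$
The last bound is Bessel's inequality. Since $K$ is a compact null set, $l(\calP)$ can be made arbitrarily small. For $y\in\bbR$ and $Y\ge1$ let
$$
q(x)=q_{y,Y}(x)=\frac{-iY}{x-y-iY}.
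$$
Then $\abs q^2=\Re q\le1$, and $\jap{qf,h}=-iY\jap{R(y+iY)f,h}$ for $f,h\in H^2$.

\begin{lemma}\label{lma.static}
There are a constant $C$ and a function $\alpha(Y)$ tending to zero as $Y\to\infty$, both depending only on $\rho$ and $K$, such that for all $t$, $y$, $Y$ and $\calP$,
$$
\norm{qu_K(t)}^4\le C\bigl(\alpha(Y)+Yl(\calP)+\norm{(\Im q)u(t)}+\abs{qu(t)}_{\calP,t}\bigr).
$$
\end{lemma}

\begin{proof}
In this proof all objects refer to $u=u(t)$. Let $Q=-iYR(y+iY)$, and let $K'\subset(0,\infty)$ be a compact set disjoint from $K$. By \eqref{b3}, the compression of $Q$ to $\Ran E(K\cup K')$ commutes with $M$ up to $O(1/Y)$. By Duhamel's formula it also commutes, up to $O(1/Y)$, with any fixed smooth function of $M$. So $\norm{E(K)QE(K')}=O(1/Y)$, with a constant that depends only on $K$, $K'$ and $\norm u$. Since $K\cup K'$ can be chosen to carry nearly all of $\rho$, we get $\jap{q(u-u_K),u_K}\to0$ as $Y\to\infty$, uniformly in $t$ and $y$.

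Let $\Pi$ be the orthogonal projection in $L^2(\bbR)$ onto the span of the $u_\Delta$, $\Delta\in\calP$. Then
\begin{equation}
\norm{qu_K}^2=\Re\jap{qu_K,u_K}\le\norm u\,\norm{\Pi(qu)}+o(1),\qquad Y\to\infty .
\label{g1}
\end{equation}
Now apply \eqref{b3} with $f=h=u_\Delta$ and $k=g_\Delta$. On the left we may replace $M$ by $M-\omega$ with $\omega\in\Delta$. This gives
$$
\abs{\jap{qu,u_\Delta}\jap{u_\Delta,\overline qu}}\le\abs{\jap{qu,g_\Delta}}\,\abs{\jap{Hu_\Delta,\overline qu}}+4\pi Y\rho(\Delta)\diam\Delta .
$$
The vectors $Hu_\Delta$ are orthogonal, and $\norm{Hu_\Delta}^2\le b\rho(\Delta)$. Divide by $\rho(\Delta)$, sum over $\Delta$, and use the inequalities of Cauchy--Schwarz and Bessel:
$$
\abs{\jap{\Pi(qu),\overline qu}}\le\sqrt b\,\norm u\,\abs{qu}_{\calP,t}+4\pi Yl(\calP).
$$
The left side is at least $\norm{\Pi(qu)}^2-2\norm u\norm{(\Im q)u}$. Together with \eqref{g1}, this proves the lemma.
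\end{proof}

\subsection{Loss of correlation}

\begin{lemma}\label{lma.dyn}
For every partition $\calP$,
$$
\lim_{Y\to\infty}\limsup_{T\to\infty}\frac1T\int_0^T\sup_{y\in\bbR}\abs{q_{y,Y}u(t)}_{\calP,t}\,dt=0 .
$$
\end{lemma}

\begin{proof}
It is enough to consider one set $\Delta\in\calP$. Put $z=y+iY$. By \eqref{b2},
$$
\jap{qu(t),g_\Delta(t)}=2\pi Y\,(W(t)e^{-itM}u_\Delta)(z).
$$
Let $t_0\le t\le t_0+\tau$. By \eqref{b4} and the resolvent identity,
$$
(W(t)f)(z)-(W(t_0)f)(z)=-\bigl(W(t_0)(L(t)-L(t_0))R(t,z)f\bigr)(z).
$$
This is $O(\tau Y^{-3/2})\norm f$, since evaluation at $z$ has norm $(4\pi Y)^{-1/2}$ on $H^2$. By \eqref{b5},
$$
W(t_0)e^{-itM}u_\Delta=H_{u(t_0)}h_t,\qquad h_t=W(t_0)e^{i(t-t_0)M}g_\Delta .
$$
Using \eqref{b2} again, we get
$$
\jap{qu(t),g_\Delta(t)}=\psi_t(y)+O(\tau Y^{-1/2}),\qquad\psi_t(y)=\jap{q_{y,Y}u(t_0),h_t}.
$$
The vector $g_\Delta$ lies in the continuous subspace of $M$. By \eqref{b7}, there is a function $\beta(\tau)\to0$, independent of $t_0$, such that
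$$
\frac1\tau\int_{t_0}^{t_0+\tau}\abs{\jap{f,h_t}}^2dt\le\beta(\tau)\norm f^2,\qquad f\in L^2(\bbR).
$$
We also have
$$
\sup_y\abs{\psi_t}^2\le\int\bigl(Y^{-1}\abs{\psi_t}^2+Y\abs{\psi_t'}^2\bigr)dy,\qquad\abs{\partial_yq}\le\frac{\abs q}Y,\qquad\int\abs q^2dy=\pi Y .
$$
So the mean of $\sup_y\abs{\psi_t}^2$ over $[t_0,t_0+\tau]$ is at most $2\pi\beta(\tau)\norm{u_0}^2$. Cover $[0,T]$ by intervals of length $\tau$. Let first $T$, then $Y$, and finally $\tau$ tend to infinity.
\end{proof}

\subsection{Proof of \eqref{a2}}

In Lemma~\ref{lma.static} the partition has to be chosen after $Y$, whereas in Lemma~\ref{lma.dyn} it has to be chosen before $Y$. We resolve this conflict by using many scales.

Fix $\delta>0$ and choose $Y_1\ge1$ so that $\alpha(Y)\le\delta$ for $Y\ge Y_1$. Given $Y_k$, choose $\calP_k$ with $Y_kl(\calP_k)\le\delta$. Then choose $Y_{k+1}\ge2Y_k$ so large that the upper limit in Lemma~\ref{lma.dyn}, for $\calP_k$ and $Y_{k+1}$, is at most $\delta$. Write $q_k=q_{y,Y_k}$.

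As $Y$ increases, $q_{y,Y}(x)$ moves monotonically along a half-circle. Also, $\abs{\Im q_{y,Y}(x)}$ is bounded by both $Y/\abs{x-y}$ and $\abs{x-y}/Y$. So, with an absolute constant,
\begin{equation}
\sum_k\bigl(\abs{q_k(x)-q_{k+1}(x)}^2+\abs{\Im q_k(x)}^2\bigr)\le C .
\label{g2}
\end{equation}
Since $\abs{q_k}^2\ge1/2$ on $(y-1,y+1)$, Lemma~\ref{lma.static} gives, for every $k$,
\begin{multline*}
\norm{u_K(t)}_{L^2(y-1,y+1)}^4\\
\le C\bigl(\delta+\norm{(\Im q_k)u(t)}+\norm{(q_k-q_{k+1})u(t)}+\abs{q_{k+1}u(t)}_{\calP_k,t}\bigr).
\end{multline*}
Average over $k=1,\dots,n$. By \eqref{g2}, the two middle terms contribute $O(n^{-1/2})$, uniformly in $t$ and $y$. Hence
$$
\limsup_{T\to\infty}\frac1T\int_0^T\sup_y\norm{u_K(t)}_{L^2(y-1,y+1)}^4dt\le C(\delta+n^{-1/2}),
$$
and so the left side is zero. The norm $\norm{u_\sic(t)-u_K(t)}$ does not depend on $t$ and can be made arbitrarily small by the choice of $K$. This deals with the first term in \eqref{a2}.

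For the second term, take a non-negative $\chi\in C_c^\infty(\bbR)$ equal to $1$ on $[0,\xi]$, and put $f=\chi(D)u_K(t)$. Then $\norm f_\infty\le C\sup_y\norm{u_K(t)}_{L^2(y-1,y+1)}$, and
$$
\norm{\1_{D\le\xi}u_K(t)}^2\le\jap{u_K(t),f}=\jap{H_{u(t)}f,g_K(t)}\le a^{-1/2}\norm{u_0}^2\norm f_\infty .
$$
The proof of Theorem~\ref{thm.main} is complete. \qed

\subsection{Proof of Corollary~\ref{cr.gen}}

By \eqref{a2}, it suffices to show that $\rho$ is purely singular continuous on a dense $G_\delta$ set. By strong resolvent continuity, $\rho$ depends continuously on $u\in H^2$ for the weak convergence of finite measures.

The measure $\rho$ is singular if and only if, for every $n$, there is an open set $U$ of Lebesgue measure less than $1/n$ with $\rho(\bbR\setminus U)<1/n$. This is a $G_\delta$ condition on $u$. It holds for rational functions, which are dense.

The set of those $u$ for which all atoms of $\rho$ have mass less than $\delta$ is open. By Baire's theorem, it remains to show that its closure contains every rational $u$. Take $n>\norm u^2/\delta$. Replace each triple $(\lambda_j,e^{i\varphi_j},\mu_j)$ of $u$ by the $n$ triples $(\lambda_{j,l},e^{i\varphi_j},\mu_j/n)$, $l=1,\dots,n$, where the $\lambda_{j,l}$ are distinct and tend to $\lambda_j$. For two triples with equal phases,
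$$
a_{kj}=-\frac i{2\pi}\frac{\lambda_k}{\lambda_j+\lambda_k},
$$
and this tends to $-i/(4\pi)$ when the singular values merge. So the new operators \eqref{a4} converge. Their limit preserves the subspace of vectors whose components do not depend on $l$, and on this subspace it is the original operator $\calB$. By \eqref{a5}, the new symbols converge to $u$ pointwise in $\bbC_+$. They have the same norm as $u$, so they converge in $H^2$. \qed

\section{Multiple singular values: proof of Theorem~\ref{thm.mult}}\label{sec.h}

On the Fourier side $H_u$ has the kernel $\frac1{2\pi}\wh u(\xi+\eta)$. Computing its Hilbert--Schmidt norm, we get
\begin{equation}
\norm{D^{1/2}u}^2=2\pi\sum_jd_j\lambda_j^2 .
\label{h1}
\end{equation}

\subsection{The energy defect}

Put $r_\delta(t)=u(t)-\sum_{c>\delta}v_c(t)$. For each $c$, the functions $v_c(t,\cdot+ct)$ lie in a compact subset of $W^{1,2}$. So $\jap{v_{c'},Dv_c}\to0$ for $c'\ne c$. For $c>\delta>\delta'$ it follows that $\jap{r_\delta,Dv_c}=\jap{r_{\delta'},Dv_c}+o(1)$. Letting $\delta'\to0$ and using Theorem~\ref{thm.main}(i), we get $\jap{r_\delta,Dv_c}\to0$. By \eqref{h1}, applied to $u(t)$ and to each $v_c(t)$,
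$$
\norm{D^{1/2}r_\delta(t)}^2\to2\pi\sum_jd_j\lambda_j^2-2\pi\sum_{c_j>\delta}\lambda_j^2 .
$$
This proves \eqref{a12}.

\subsection{A resolvent bound}

Fix $0<\alpha<1/2$ and let $\mathcal W=H^2\cap W^{\alpha,2}$.

\begin{lemma}\label{lma.res}
On $\mathcal W$, the operators $H_{u(t)}$ and $(H_{u(t)}^2-\zeta)^{-1}$ are bounded uniformly in $t$, and locally uniformly in $\zeta$ outside the spectrum of $M$.
\end{lemma}

\begin{proof}
We have $\int_0^\xi(1+\xi)^{2\alpha}(1+\eta)^{-2\alpha}d\eta\le C\xi$. So the Hilbert--Schmidt norm of $H_{u(t)}$ on $\mathcal W$ is at most $C\norm{D^{1/2}u(t)}$, which is constant by \eqref{h1}. Hence the trace norm $\norm A_1$ of $A=\zeta^{-1}H_{u(t)}^2$ on $\mathcal W$ is bounded. We use the inequality
$$
\norm{(1-A)^{-1}}\le\frac{e^{\norm A_1}}{\abs{\det(1-A)}},
$$
see \cite[Section V.5]{GK}. Root vectors in $\mathcal W$ are root vectors in $H^2$. So the determinant is a subproduct of $\prod_k(1-\lambda_k^2/\zeta)^{d_k}$, and its modulus is at least $\prod_k\min\{1,\abs{1-\lambda_k^2/\zeta}\}^{d_k}>0$.
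\end{proof}

\subsection{The growth of Sobolev norms}

Let $d_j\ge2$ and $t\ge1$. By Lemma~\ref{lma.blocks}, $X_j(t)$ is unitarily equivalent to $X_j+\frac t{2\pi}\jap{\cdot,u_j}u_j$. By interlacing, its lowest eigenvalue $y$ stays bounded. Let $f$ be a corresponding unit eigenvector. The eigenvalue equation gives $\abs{\jap{f,u_j(t)}}\le C/t$, and so $\abs{I_+f}\le C/t$. By \eqref{c5},
\begin{equation}
(B-y)f=(I_+f)\,w,
\label{h2}
\end{equation}
where, with all objects taken at time $t$,
$$
w=\sum_ka_{kj}g_k=-\frac i{4\pi\lambda_j^2}H_uu_j+\frac i{2\pi}\sum_{k\ne j}\frac{H_uu_k-\lambda_je^{i\varphi_j}u_k}{\lambda_j^2-\lambda_k^2}.
$$
Thus $w=\phi_1(H_u^2)H_uu+e^{i\varphi_j}\phi_2(H_u^2)u$, where $\phi_1$ and $\phi_2$ are fixed functions, holomorphic near the spectrum. By Cauchy's formula and Lemma~\ref{lma.res}, $w$ is bounded in $\mathcal W$ uniformly in $t$.

Integrating \eqref{h2} on the Fourier side, we obtain
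$$
\abs{\wh f(\xi)}\le\abs{I_+f}\Bigl(1+\int_0^\xi\abs{\wh w(\eta)}d\eta\Bigr)\le\frac Ct(1+\xi)^{1/2-\alpha}.
$$
So $\norm{S(\Xi)^*f}^2\ge1/2$ for $\Xi=c_0t^{1/(1-\alpha)}$, if $c_0>0$ is small and $t$ is large. Since $f=H_{u(t)}k$ with $\norm k=1/\lambda_j$, we get
$$
\frac{\lambda_j^2}2\le\norm{S(\Xi)^*H_{u(t)}}^2\le\frac1{4\pi^2}\int_\Xi^\infty(\xi-\Xi)\abs{\wh u(t,\xi)}^2d\xi\le C\,\Xi^{1-2s}\norm{u(t)}_{W^{s,2}}^2 .
$$
Hence $\norm{u(t)}_{W^{s,2}}\ge c_1t^{(2s-1)/(2-2\alpha)}$ with $c_1>0$. Since $\alpha$ can be taken arbitrarily close to $1/2$, the theorem follows. \qed

\end{document}
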